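\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\br}[1]{\llbracket #1\rrbracket}

\begin{document}

\title[Generic rough incompressible flows]{Anomalous dissipation and selection for generic rough incompressible flows}
\author{Claude}
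\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a \emph{generic} incompressible flow dissipates passive scalars anomalously. Generic means prevalent among the divergence-free fields in $L^q_tC^\alpha_x$ on $\T^d$, $d\ge2$, and the threshold is $\alpha_c=\max\{1/2,1/q\}$. Below it, almost every field dissipates all data on all time intervals. Above it, almost no field dissipates any datum. For $q=\infty$ and every $\alpha\in(0,1)$ we also prove a selection principle: for almost every field, vanishing diffusivity and mollification of the velocity converge to one and the same solution of the transport equation. If moreover $\alpha<1/2$, dissipation and a gain of Sobolev regularity hold uniformly over all diffusivities, and the limiting particle motion has square integrable transition densities.

\medskip
\noindent\textbf{MSC(2020):} 35Q35, 35Q49, 37C20, 60H50, 76F25.
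\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the limit $\nu\to0$ in the advection--diffusion equation
\begin{equation}\label{eq:ade}
\partial_tf+u\cdot\nabla f=\nu\Delta f,\qquad \nabla\cdot u=0,
\end{equation}
on $[0,1]\times\T^d$, where $\T^d=\R^d/\Z^d$, $d\ge2$ and $\nu\in(0,1]$. Solutions satisfy
\begin{equation}\label{eq:energy}
\|f_s\|_{L^2}^2-\|f_t\|_{L^2}^2=2\nu\int_s^t\|\nabla f_r\|_{L^2}^2\dd r .
\end{equation}
For Lipschitz $u$ and a fixed datum, the right-hand side tends to zero with $\nu$. The theory of scalar turbulence postulates that for rough $u$ it does not, and regards this \emph{anomalous dissipation} as the rule. The rigorous examples, on the other hand, are specially designed fields or particular random models. We ask what happens for almost every field of a given regularity.

Galeati and Gubinelli \cite{GG} posed the question of generic behaviour for shear flows, giving ``almost every'' the meaning of prevalence \cite{HSY} (see Section~\ref{sec:prev}). They showed that almost every shear of regularity $\alpha$ dissipates at the rate $\nu^{\alpha/(\alpha+2)}$, up to an arbitrarily small loss in the exponent. This rate vanishes with $\nu$. We keep their notion of genericity and remove the shear structure.

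Let $E^{q,\alpha}$ be the Banach space of divergence-free fields in $L^q([0,1];C^\alpha(\T^d))$. We always assume
\begin{equation}\label{eq:range}
q\in(1,\infty],\qquad \alpha\in(0,1),\qquad \alpha>\tfrac2q-1 .
\end{equation}
The last condition is void for $q\ge2$. Its only role is to make \eqref{eq:ade} well posed for $\nu>0$. We write $S^\nu_{s,t}:f_s\mapsto f_t$ for the solution operator, $f^\nu_t=S^\nu_{0,t}f_0$, and $\|\cdot\|_\circ$ for the operator norm on mean-zero $L^2$ functions.

\begin{theorem}[The threshold]\label{thm:threshold}
Assume \eqref{eq:range} and set $\alpha_c=\max\{1/2,1/q\}$.
\begin{enumerate}[i.]
\item If $\alpha<\alpha_c$, then almost every $u\in E^{q,\alpha}$ satisfies
\begin{equation}\label{eq:AD}
\liminf_{\nu\to0}\|S^\nu_{s,t}\|_\circ<1\qquad\forall\,0\le s<t\le1 .
\end{equation}
In particular $\limsup_{\nu\to0}\nu\int_0^t\|\nabla f^\nu_r\|^2_{L^2}\dd r>0$ for every $t>0$ and every nonconstant $f_0\in L^2$.
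\item If $\alpha>\alpha_c$, then for almost every $u\in E^{q,\alpha}$ we have $\nu\int_0^1\|\nabla f^\nu_r\|^2_{L^2}\dd r\to0$ as $\nu\to0$, for every $f_0\in L^2$.
\end{enumerate}
\end{theorem}

Anomalous dissipation forces nonuniqueness for the transport equation, run backward in time \cite{DEIJ}. One then wants to know whether the natural regularizations single out a solution. For general H\"older fields they do not \cite{CCS}. For generic ones they do. Fix a smooth probability density $\varrho$ supported in the unit ball of $\R^d$, and let $\varrho_\eps=\eps^{-d}\varrho(\cdot/\eps)$.

\begin{theorem}[Selection]\label{thm:selection}
Let $\alpha\in(0,1)$. For almost every $u\in E^{\infty,\alpha}$ and all $0\le s<t\le1$, the operators $S^\nu_{s,t}$ converge in the weak operator topology of $L^2$ to a limit $S^0_{s,t}$ as $\nu\to0$. The solution operators of $\partial_tf+(u*\varrho_{2^{-n}})\cdot\nabla f=0$ converge, in the same topology, to the same limit as $n\to\infty$.
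\end{theorem}

Below the threshold we obtain a much more precise picture, with no subsequences.

\begin{theorem}[The turbulent regime]\label{thm:turbulent}
Let $\alpha\in(0,1/2)$. There is $\sigma=\sigma(\alpha,d)>0$ such that almost every $u\in E^{\infty,\alpha}$ has the following properties.
\begin{enumerate}[a)]
\item Uniform dissipation: $\sup_{\nu\in(0,1]}\|S^\nu_{s,t}\|_\circ<1$ for all $0\le s<t\le1$.
\item Anomalous regularization:
\[\int_0^1\sup_{\nu\in(0,1]}\|S^\nu_{0,t}\|^2_{L^2\to H^\sigma}\dd t<\infty .\]
Hence, for every $f_0\in L^2$, the solutions $f^\nu$ converge strongly in $L^2([0,1]\times\T^d)$ as $\nu\to0$.
\item Spontaneous stochasticity: $\sup_{t-s\ge\delta}\|S^0_{s,t}\|_{\HS}<\infty$ for every $\delta>0$, where $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm. Hence, for all $s<t$ and Lebesgue almost every $x$, the integral curves of $u$ issued from $(s,x)$ fill a set of positive volume at time $t$.
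\end{enumerate}
\end{theorem}

If $u$ is repeated periodically in time, part a) gives exponential decay at a rate independent of $\nu$.

The value of $\alpha_c$ has a simple heuristic explanation. Consider eddies of size $\ell$ and speed $\ell^\beta$, present during a fraction $\ell^\theta$ of the time. They are compatible with $u\in E^{q,\alpha}$ when $\alpha<\beta+\theta/q$. In a generic field, the large scales sweep a particle across such an eddy in a time of order $\ell$. The particle therefore receives $\ell^{\theta-1}$ unrelated kicks of size $\ell^{1+\beta}$. These separate two particles by more than $\ell$ when $2\beta+\theta<1$. Under this constraint, with $\beta,\theta\ge0$, the supremum of $\beta+\theta/q$ is $\alpha_c$. Counting arguments of this kind were used for Gaussian ensembles in \cite{CGHKV}.

\medskip
\noindent\textbf{Relation with existing literature.} The earlier results closest to ours fall into three groups.
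\begin{itemize}
\item \emph{Deterministic examples.} The first one, in $L^1_tC^\alpha_x$, is due to Drivas, Elgindi, Iyer and Jeong \cite{DEIJ}. Fields in $L^\infty_tC^\alpha_x$, for any $\alpha<1$, were built in \cite{CCS,EL}. Armstrong and Vicol \cite{AV} treated all $H^1$ data for $\alpha<1/3$ by iterated homogenization. Their method was developed in \cite{BSW,BSW2}, and \cite{BSW} includes a density statement for the drift. Hess-Childs and Rowan \cite{HR} constructed, for each $\alpha<1$, a field with total dissipation of all data, anomalous regularization and Richardson dispersion. By Theorem~\ref{thm:threshold}, such behaviour is exceptional in $E^{\infty,\alpha}$ when $\alpha>1/2$.
\item \emph{Random models.} For Kraichnan's white-in-time field, spontaneous stochasticity, a canonical limit, anomalous dissipation and regularization are known \cite{BGK,LR,Ro,GGM}. Fefferman and Mayboroda \cite{FM} proved Richardson dispersion and anomalous dissipation for a model with finite correlation times, in which small eddies are carried by larger ones. For autonomous random fields, absence of anomalous dissipation is proved under suitable assumptions in \cite{BBDM}. The uniqueness threshold $1/2$ appears in that setting in the work of Colombo, Hess-Childs and Rowan \cite{CHR}.
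\item \emph{Selection.} It fails in general, both for mollification \cite{CCSp,DG,CCS} and for vanishing diffusivity \cite{CCS,HT}. Beyond the range of uniqueness, vanishing diffusivity is known to select a solution for fields that are $BV$ away from the initial time \cite{MPS}.
\end{itemize}
To our knowledge, neither anomalous dissipation nor selection in a regime of nonuniqueness was known to be prevalent in any space. As stressed in \cite{GG}, an almost sure statement about one random model does not give prevalence. One needs a random field $W$ such that the conclusion holds for $b+W$ for \emph{every} $b\in E^{q,\alpha}$. Here $b$ may be stronger than $W$ at all small scales, and may be any of the counterexamples above. Part ii.\ of Theorem~\ref{thm:threshold} is a short consequence of a theorem of Galeati and Gerencs\'er \cite{GaGe}; our contribution lies in the other statements.

\medskip
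\noindent\textbf{Structure of the proof.} We take for $W$ a sum of independent bursts of eddies, and study the motion of two particles in $b+W$, averaged over $W$. There are three steps.
\begin{enumerate}[1.]
\item A small change in the coefficients of one burst steers two nearby configurations of particles onto each other (Lemma~\ref{lem:coupling}). This is a version of asymptotic coupling \cite{Ha,KS}. It yields an energy inequality for the two-particle motion which is not affected by the divergence-free drift $b$.
\item When $\alpha<\alpha_c$, this inequality gives heat kernel bounds uniform in $\nu$ (Proposition~\ref{prop:ultra}). The idea goes back to Nash and Moser, and was used for the Kraichnan model in \cite{Ro}. It follows that only boundedly many sets can be transported with almost no dissipation. One further burst then destroys each of them (Proposition~\ref{prop:gap}).
\item For every $\alpha$, the same inequality gives the averaged two-point function almost $\frac1{2(1+\alpha)}$ derivatives. This exceeds the exponent $\frac{1-\alpha}2$ required by commutator estimates of Constantin--E--Titi type \cite{CET,DEIJ}. All regularizations therefore have the same second moments in the limit, mixed moments included, and so they converge (Proposition~\ref{prop:cauchy}).
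\end{enumerate}

\begin{remark}
Theorems~\ref{thm:selection} and~\ref{thm:turbulent} also hold for almost every divergence-free field in $C([0,1];C^\alpha)$ or in $C^\alpha([0,1]\times\T^d)$. Indeed, the field $W$ used to prove them is bounded in $C^{\alpha'}([0,1]\times\T^d)$ for some $\alpha'>\alpha$, so its law is tight on these spaces too.
\end{remark}

\noindent\textbf{Structure of the paper.} Section~\ref{sec:prelim} introduces $W$ and proves the coupling estimate. Section~\ref{sec:AD} proves Theorem~\ref{thm:threshold}, and Section~\ref{sec:sel} proves Theorems~\ref{thm:selection} and~\ref{thm:turbulent}. Section~\ref{sec:further} lists what remains open.

\medskip
\noindent\textbf{Notations and conventions.} We write $\|\cdot\|_p$ for the $L^p$ norm, and $\|\cdot\|$ for both the $L^2$ norm and the operator norm on $L^2$. We set $\delta_hg=g(\cdot+h)-g$ and $\|\mu-\mu'\|_\TV=\sup_A|\mu(A)-\mu'(A)|$. An operator is \emph{doubly stochastic} if it preserves positivity, constants and integrals; it is then a contraction on every $L^p$. The symbols $\PP,\E$ refer to the velocity field, and $\mathbf E$ to the noise driving the particles. Constants $C$, and those implicit in $\lesssim$, may depend on $b$, but never on $\nu$ or on the realization of $W$. Exponents $c>0$ may change from line to line and do not depend on $b$.

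\section{Preliminaries}\label{sec:prelim}

\subsection{Prevalence}\label{sec:prev}

A subset of a Banach space $E$ is \emph{prevalent} if it contains a Borel set $\mathcal A$ with the following property: there is an $E$-valued random variable $W$, with tight law, such that
\begin{equation}\label{eq:prev}
\PP(b+W\in\mathcal A)=1\qquad\forall\,b\in E .
\end{equation}
A property holds for \emph{almost every} element of $E$ if it holds on a prevalent set. Prevalent sets are dense and stable under countable intersections. In finite dimensions they are the sets of full Lebesgue measure \cite{HSY}.

\subsection{Stochastic characteristics}\label{sec:char}

Let $B^H$ be a fractional Brownian motion in $\R^d$; for $H>1$ it is the primitive of $B^{H-1}$. We use the following part of \cite[Theorem 1.4]{GaGe}.

\begin{theorem}[Galeati--Gerencs\'er]\label{thm:GaGe}
Let $H\in(0,\infty)\setminus\mathbb N$, $\bar q\in(1,2]$ and $\alpha\in(0,1)$ satisfy $\alpha>1-\frac1H(1-\frac1{\bar q})$. For $b\in L^{\bar q}_tC^\alpha_x$ and $x\in\R^d$, the equation
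\[X_t=x+\int_0^tb_r(X_r)\dd r+B^H_t\]
has a strong solution, and for almost every realization of $B^H$ this is its only continuous solution. Moreover $\mathbf E\sup_t|X_t-\tilde X_t|\lesssim|x-\tilde x|+\|b-\tilde b\|_{L^{\bar q}_tC^{\alpha-1}_x}$ for drifts $b,\tilde b$ in a bounded subset of $L^{\bar q}_tC^\alpha_x$.
\end{theorem}

By \eqref{eq:range}, the theorem applies with $H=1/2$ and $\bar q=\min\{q,2\}$ to
\begin{equation}\label{eq:sde}
\mathrm dX_t=u_t(X_t)\dd t+\sqrt{2\nu}\dd B_t,\qquad u\in E^{q,\alpha}.
\end{equation}
For $I=[s,t]$ let $K^\nu_Ig(x)=\mathbf E[g(X_t)\mid X_s=x]$. By the Feynman--Kac formula, $S^\nu_I=S^\nu_{s,t}$ is the analogous operator for the reversed drift $-u_{1-\cdot}$ on $1-I$. The stability estimate shows that these operators are limits of those with smooth drifts, and that they preserve Lipschitz functions. This justifies the usual energy computations, first for Lipschitz data and then by density.

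In particular, the operators are doubly stochastic, $K^\nu_I=(S^\nu_I)^*$, and \eqref{eq:energy} holds. Moreover
\[\langle(S^\nu_I-S^{\nu'}_I)f,g\rangle=(\nu'-\nu)\int_s^t\langle\nabla S^\nu_{s,r}f,\nabla K^{\nu'}_{[r,t]}g\rangle\dd r .\]
Together with \eqref{eq:energy}, this gives $\|S^\nu_I-S^{\nu'}_I\|\le|\nu-\nu'|/(2\sqrt{\nu\nu'})$. Subdividing the range between $\nu$ and $\nu'$, we obtain
\begin{equation}\label{eq:lognu}
\|S^\nu_I-S^{\nu'}_I\|\le\tfrac12|\log(\nu/\nu')| .
\end{equation}

A \emph{regularization} is a pair $\kappa=(\nu,\eps)\in[0,1]^2\setminus\{(0,0)\}$, of size $|\kappa|=\max\{\nu,\eps\}$. We define $K^\kappa_I$ and $S^\kappa_I$ as above, with $u$ replaced by $u*\varrho_\eps$ when $\eps>0$. We identify $\nu$ with $(\nu,0)$. The matrix elements $\langle S^\kappa_If,g\rangle$ are continuous functions of $u\in E^{q,\alpha}$.

\subsection{A class of transverse measures}\label{sec:W}

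Fix exponents such that
\begin{equation}\label{eq:param}
0<a\le\alpha,\quad a<\beta<1,\quad 1+\beta<\eta<\frac1{1-a},\quad 0\le\theta<1,\quad \alpha<\beta+\frac\theta q .
\end{equation}
Since $1+a<1/(1-a)$, the second and third conditions can be met with $\beta$ and $\eta-1$ arbitrarily close to $a$.

Let $\chi\in C_c^\infty(1,2)$ be nonnegative with integral one. Let $\phi$ be the convolution of $\prod_i(1-|y_i|)_+$ with an even, smooth, compactly supported probability density on $\R^d$. Say that $\phi$ is supported in $\{|y|\le R_0\}$. We have $\sum_{m\in\Z^d}\phi(y-m)=1$ and $\sum_mm\,\phi(y-m)=y$. Differentiating these identities gives, for all $v,y,y_0\in\R^d$,
\begin{equation}\label{eq:reproduce}
\sum_{m\in\Z^d}\Xi(v,m-y_0)\nabla\phi(y-m)=v,\qquad\text{where }\ \Xi(v,y):=\frac{v\otimes y-y\otimes v}{d-1}.
\end{equation}

To each dyadic interval $J\subset[0,1]$, of length $\ell$, we attach the following random variables, all independent:
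\begin{itemize}
\item a switch $e_J\in\{0,1\}$ with $\PP(e_J=1)=\ell^\theta$;
\item a time $t_J$, uniform in $J$;
\item antisymmetric $d\times d$ matrices $\xi^\pm_{J,k,m}$, for $k\ge1$ and $m\in\Z^d/\ell^{-1}\Z^d$, whose entries above the diagonal are independent and uniform in $[-1,1)$.
\end{itemize}
With $\ell_k=2^{-k}\ell$, we define the \emph{burst} $W_J$ and the field $W$ by
\[
W_J(t,x)=e_J\sum_{\pm}\sum_{k\ge1}\ell_k^\beta\,\chi\Big(\pm\frac{t-t_J}{\ell_k}\Big)\sum_{m\in\Z^d}\xi^\pm_{J,k,m}\,(\nabla\phi)\Big(\frac x\ell-m\Big),\qquad W=\sum_JW_J .
\]
Each $W_J$ is divergence free, belongs to $C_tC^1_x$, and vanishes for $t$ outside the tripled interval $3J$. It satisfies $\|W_J\|_\infty+\ell\|\nabla W_J\|_\infty\lesssim e_J\ell^\beta$. Hence $\|W_t\|_{C^a}$ is bounded by a deterministic constant, and
\[\E\Big\|\sum_{|J|=\ell}W_J\Big\|_{E^{q,\alpha}}\lesssim\ell^{\beta-\alpha+\theta/q}.\]
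So the series converges almost surely in a separable closed subspace of $E^{q,\alpha}$, and the law of $W$ is tight.

From now on we fix $b\in E^{q,\alpha}$ and, except in Section~\ref{sec:above}, we set $u=b+W$. There is a deterministic $L\in L^q(0,1)$ such that, for every realization of $W$,
\[|u_t(x)|\le L(t),\qquad|u_t(x)-u_t(y)|\le L(t)|x-y|^a .\]
The same bounds hold for $u*\varrho_\eps$.

For an interval $I\subset[0,1]$, let $\E_I$ denote integration over the variables attached to those $J$ with $3J\subset I$, all other variables being frozen. Given two regularizations, we define the \emph{two-particle operator}
\[P_I=\E_I\big[K_I^{\kappa_1}\otimes K_I^{\kappa_2}\big].\]
It is a doubly stochastic Markov kernel on $\T^{2d}$. It depends on the frozen variables, and all our bounds are uniform in them. The variables integrated by $\E_I$ affect $u$ only during $I$. Therefore, if $I$ is split into consecutive intervals $I_1,\dots,I_n$, then
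\begin{equation}\label{eq:factor}
P_I=\E_I[P_{I_1}\cdots P_{I_n}] .
\end{equation}
This identity replaces the Markov property. Finally, $-W_{1-t}$ has the same structure as $W_t$. So estimates for $P_I$ and $K_I$ also hold for their adjoints, with the order of time reversed. We call this \emph{time reversal}.

\subsection{A coupling estimate}

Consider $n$ particles moving in the field $u$, with regularizations $\kappa_i=(\nu_i,\eps_i)$ and independent Brownian motions $B^i$.

\begin{lemma}\label{lem:coupling}
For all $M,n\ge1$ there are $R,C,\ell_*>0$ with the following property. Let $J$ be dyadic, of length $\ell\le\ell_*$, and freeze all variables except $\xi^-_J=(\xi^-_{J,k,m})_{k,m}$. Suppose that $e_J=1$, that $s\in[t_J-8\ell,t_J-\ell]\cap[0,1]$, and that
\begin{equation}\label{eq:goodtime}
\int_r^{t_J}L\le M(t_J-r)\qquad\forall\,r\in[s,t_J].
\end{equation}
Suppose also that one of the following holds:
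\begin{enumerate}[(a)]
\item $\nu_i\ge\ell^\eta$ for all $i$;
\item $|\kappa_i|\le(8\ell)^\eta$ for all $i$.
\end{enumerate}
Let $Q(x,\cdot)$ be the law at time $t_J$, averaged over $\xi_J^-$, of the particles started from $x=(x^1,\dots,x^n)$ at time $s$. If $|x^i-x^j|\ge R\ell$ for $i\ne j$, and $|x^i-y^i|\le(8\ell)^\eta$ for all $i$, then
\[\|Q(x,\cdot)-Q(y,\cdot)\|_\TV\le C\ell^c .\]
\end{lemma}

\begin{proof}
For $k\ge1$ set $s_k=t_J-2\ell_k$ and $\rho_k=2(16\ell_k)^\eta$. The coefficients $\xi_{k,m}:=\xi^-_{J,k,m}$ act only during $[s_k,s_{k+1}]$. We lift all paths to $\R^d$.

\emph{Step 1: a feedback control.} Let $D$ be an absolutely continuous path with $|D_s|\le\rho_1/2$ and $|\dot D-v|\le L|D|^a$, where $v=0$ on $[s,s_1]$ and
\begin{equation}\label{eq:control}
v_t=-\ell_k^{-1}\chi\Big(\frac{t_J-t}{\ell_k}\Big)D_{s_k}\qquad\text{for }t\in[s_k,s_{k+1}].
\end{equation}
We claim that $|D_{s_k}|\le\rho_k$ for all $k$, so that $D_{t_J}=0$. Since $1+a\eta>\eta$, we may choose $\ell_*$ so that
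\[16M\ell_k(2\rho_k)^a<\rho_{k+1}\le\rho_k/2\qquad\forall\,k\ge1 .\]
By \eqref{eq:goodtime} we have $\int_s^{s_1}L\le16M\ell_1$, and a continuity argument gives $|D_{s_1}|\le\rho_1$. Suppose now that $|D_{s_k}|\le\rho_k$. On $[s_k,s_{k+1}]$, the path $D_t$ is the sum of an error term and of $D_{s_k}$ times a factor decreasing from $1$ to $0$. As long as $|D|\le2\rho_k$, the error is at most $2M\ell_k(2\rho_k)^a<\rho_{k+1}$. So $|D|<2\rho_k$ throughout, and $|D_{s_{k+1}}|\le\rho_{k+1}$.

\emph{Step 2: case (a).} Freeze $\xi$ as well. Let $X^i$ start from $x^i$. Let $Y^i$ start from $y^i$, with the same Brownian motion and with the additional drift $v^i$ given by \eqref{eq:control} for $D^i=Y^i-X^i$. By Step~1, $Y_{t_J}=X_{t_J}$ and
\[\nu_i^{-1}\int|v_t^i|^2\dd t\lesssim\ell^{-\eta}\sum_k\rho_k^2/\ell_k\lesssim\ell^{\eta-1}.\]
By Girsanov's theorem and Pinsker's inequality, the law of $Y$ is within $C\ell^{(\eta-1)/2}$ in total variation of the law of the uncontrolled particles started from $y$.

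\emph{Step 3: case (b).} Here we produce the control by changing the coefficients. Put $R_1=8M+3+R_0$ and $R=2R_1+1$. Take $\ell_*$ so small that $(8\ell)^\eta\le\ell$ and $R\ell<1/2$. Let $X$ start from $x$ and move in $u$. Let $Y$ start from $y$ and move, with the same Brownian motions, in the field $\tilde u$ built from the coefficients
\[
\tilde\xi_{k,m}=\xi_{k,m}-\ell_k^{-1-\beta}\sum_{i=1}^n\one_{|m-x^i/\ell|\le R_1}\;\Xi\big(D^i_{s_k},\,m-x^i/\ell\big),\qquad D^i=Y^i-X^i .
\]
In this formula the entries above the diagonal are reduced modulo $2$ to $[-1,1)$, and the others are fixed by antisymmetry. The definition is recursive in $k$: the shift at step $k$ depends only on the Brownian motions and on the $\xi_{k',m}$ with $k'<k$. Hence $\tilde\xi$ has the same law as $\xi$ and is independent of the Brownian motions. In particular $Y_{t_J}$ has law $Q(y,\cdot)$.

Outside an event of probability $C\ell^{\eta-1}$, we have $\sqrt{2\nu_i}\,|B^i_t-B^i_s|\le\ell$ on $[s,t_J]$ for all $i$. Fix such Brownian paths. Then $X^i$ and $Y^i$ stay within distance $(8M+2)\ell$ of $x^i$. Until a reduction modulo $2$ is first needed, \eqref{eq:reproduce} shows that $\tilde u_t-u_t$ equals the constant $v^i_t$ on the ball of radius $(8M+3)\ell$ around $x^i$. After mollification at scale $\eps_i\le\ell$, this remains true on the ball of radius $(8M+2)\ell$. So Step~1 applies to $D^i$ up to that moment.

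The probability that the first reduction occurs at step $k$ is therefore at most $C\rho_k\ell_k^{-1-\beta}$. Summing over $k$, we find that $X_{t_J}=Y_{t_J}$ outside an event of probability $C\ell^{\eta-1-\beta}$.
\end{proof}

For $z=(x^1,x^2)\in\T^{2d}$, let $w(z)\in[-\frac12,\frac12)$ be the first coordinate of $x^1-x^2$. Set $\mathcal O_r=\{|w|\ge r\}$.

\begin{corollary}[Energy inequality]\label{cor:energy}
For every $M\ge1$ there are $R,C,\tau_*>0$ with the following property. Let $I$ have length $\tau\le\tau_*$ and satisfy $\int_IL\le M\tau$. Suppose that $\kappa_1=\kappa_2=(\nu,0)$, or that $|\kappa_1|,|\kappa_2|\le\tau^\eta$. Then, for $g\in L^2(\T^{2d})$ and $|h|\le\tau^\eta$,
\[\|\delta_hP_Ig\|^2_{L^2(\mathcal O_{R\tau})}\le C\tau^{-\theta}\big(\|g\|^2-\|P_Ig\|^2\big).\]
\end{corollary}

\begin{proof}
Let $s=\min I$. Choose a dyadic $J$ of length $\ell\in(\tau/8,\tau/4]$ with $3J\subset I$. By the weak type inequality for the one-sided maximal function of $L\one_I$, condition \eqref{eq:goodtime} with constant $16M$ fails only for a set of values of $t_J$ of measure at most $\tau/16<\ell/2$. So Lemma~\ref{lem:coupling} applies with probability at least $\ell^\theta/2$ with respect to $(e_J,t_J)$. For small $\tau_*$ the bound it gives is at most $1/2$.

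The evolution after $t_J$ does not involve $\xi_J^-$, and so cannot increase the total variation distance. Thus, for $z\in\mathcal O_{R\tau}$, the measures $P_I(z,\cdot)$ and $P_I(z+h,\cdot)$ have a common part of mass at least $\ell^\theta/4$. Let $V(z)$ be the variance of $g$ under $P_I(z,\cdot)$. Integrating the inequality
\[|\delta_hP_Ig(z)|^2\le2|g(\cdot)-P_Ig(z)|^2+2|g(\cdot)-P_Ig(z+h)|^2\]
against the common part gives $|\delta_hP_Ig(z)|^2\le8\ell^{-\theta}(V(z)+V(z+h))$. It remains to note that $\int V=\|g\|^2-\|P_Ig\|^2$, because $P_I$ preserves integrals.
\end{proof}

\section{Anomalous dissipation}\label{sec:AD}

\subsection{No dissipation above the threshold}\label{sec:above}

\begin{proposition}\label{prop:above}
Let $\alpha>\alpha_c$. There is a continuous Gaussian process $V:[0,1]\to\R^d$ with the following property. For every $b\in E^{q,\alpha}$, almost surely the field $u=b+V$ satisfies $\|S^\nu_{0,1}f\|\to\|f\|$ as $\nu\to0$, for all $f\in L^2$.
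\end{proposition}

\begin{proof}
Let $\bar q=\min\{q,2\}$, so that $\alpha_c=1/\bar q$. Theorem~\ref{thm:GaGe} then applies with some $H\in(1,2)$. Set $V_t=-B^{H-1}_{1-t}$. The backward characteristics of $u$ solve
\[Y_t=x-\int_0^tb_{1-r}(Y_r)\dd r+B^H_t .\]
The set of pairs $(V,x)$ for which this equation has a unique solution $Y^x$ is Borel, because the diameter of the solution set is upper semicontinuous. By Theorem~\ref{thm:GaGe} and Fubini's theorem, almost surely uniqueness holds for almost every $x$.

For such $x$, the Arzel\`a--Ascoli theorem shows that the backward stochastic characteristics converge to $Y^x$ as $\nu\to0$. So $S^\nu_{0,1}f(x)\to f(Y^x_1)$ for continuous $f$. Applying this to both $f$ and $f^2$ gives
\[\lim_{\nu\to0}\|S^\nu_{0,1}f\|^2=\int f(Y_1^x)^2\dd x=\lim_{\nu\to0}\int S^\nu_{0,1}(f^2)=\|f\|^2 .\]
The general case follows by density.
\end{proof}

\subsection{Heat kernel bounds}

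In the rest of Section~\ref{sec:AD} we take $\kappa_1=\kappa_2=(\nu,0)$ and often omit $\nu$. Besides \eqref{eq:param}, we assume
\begin{equation}\label{eq:gamma}
\gamma:=\tfrac{3-\theta}2-\eta>0 .
\end{equation}
Note that $\gamma<1/2$. Let $\mathcal T_M$ be the set of times $t$ such that $\int_IL\le M|I|$ for all intervals $I\subset[0,1]$ containing $t$, and write $|I|_M=|I\cap\mathcal T_M|$. By the maximal inequality, $|I|_M\to|I|$ as $M\to\infty$. If $q=\infty$, then $|I|_M=|I|$ for large $M$.

\begin{proposition}\label{prop:ultra}
There is $p=p(\gamma,d)$ such that $\|P_I\|_{L^1\to L^\infty}\lesssim_M|I|_M^{-p}$ for every interval $I\subset[0,1]$.
\end{proposition}

\begin{proof}
Let $I=[s,T]$, $\|g\|=1$ and $G_t=P_{[t,T]}g$. For $U\subset\T^{2d}$ put
\[\br{G}_U^2=\E_I\int_{I\cap\mathcal T_M}\|G_t\|^2_{L^2(U)}\dd t .\]

\emph{Step 1: increments away from the diagonal.} Fix $\tau\le\tau_*$ and $|h|\le\tau^\eta$. Define $F_t=G_t$ for $t>T-\tau$, and recursively $F_t=P_{[t,t+\tau]}F_{t+\tau}$ for $t\le T-\tau$. By \eqref{eq:factor}, $G_t=\E_{[t,T]}F_t$. Jensen's inequality and Corollary~\ref{cor:energy} give
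\[
\br{\delta_hG}^2_{\mathcal O_{R\tau}}\le\br{\delta_hF}^2_{\mathcal O_{R\tau}}\lesssim\tau+\tau^{-\theta}\,\E_I\int_{s\le t\le T-\tau}\big(\|F_{t+\tau}\|^2-\|F_t\|^2\big)\dd t\lesssim\tau^{1-\theta}.
\]
Here we used that the integrand is nonnegative and that the integral telescopes.

Now let $r$ be small and $\tau=r/R$. A translation of length at most $2r$ splits into $O(r^{1-\eta})$ translations of length at most $\tau^\eta$. Hence
\begin{equation}\label{eq:chain}
\br{\delta_hG}_U\lesssim r^\gamma\qquad\text{if }|h|\le2r\text{ and }U+[0,1]h\subset\mathcal O_r .
\end{equation}

\emph{Step 2: a Hardy inequality.} Let $U_r=\{r\le w<2r\}$. The slab $U_{2r}$ is the disjoint union of the translates of $U_r$ by $r$ and by $2r$ in the first coordinate of $x^1$. So \eqref{eq:chain} gives $\sqrt2\,\br G_{U_r}\le\br G_{U_{2r}}+Cr^\gamma$, that is,
\[r^{-\gamma}\br G_{U_r}\le2^{\gamma-1/2}(2r)^{-\gamma}\br G_{U_{2r}}+C .\]
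Since $\gamma<1/2$ and $\br G_{\T^{2d}}\le1$, iteration yields $\br G_{U_r}\lesssim r^\gamma$. The same holds for negative $w$. Summing over dyadic slabs, we get $\br G_{\{|w|<r\}}\lesssim r^\gamma$.

Let $|h|=r$. We apply \eqref{eq:chain} on $\mathcal O_{3r}$. The complement of this set and its translate by $h$ both lie in $\{|w|<5r\}$. Therefore $\br{\delta_hG}_{\T^{2d}}\lesssim|h|^\gamma$, and so
\[\E_I\int_{I\cap\mathcal T_M}\|G_t\|_{H^{\gamma/2}}^2\dd t\lesssim1 .\]

\emph{Step 3: iteration.} Choose $\lambda>1$ such that $H^{\gamma/2}(\T^{2d})\subset L^{2\lambda}$. By \eqref{eq:factor}, $\|P_Ig\|_{2\lambda}\le\E_I\|G_t\|_{2\lambda}$ for every $t\in I$. Averaging over $t\in I\cap\mathcal T_M$ gives $\|P_I\|_{L^2\to L^{2\lambda}}\le C|I|_M^{-1/2}$. We interpolate with the contraction on $L^\infty$. With $p_k=2\lambda^k$, we obtain
\[\|P_I\|_{L^{p_k}\to L^{p_{k+1}}}\le\big(C|I|_M^{-1/2}\big)^{\lambda^{-k}}\qquad\text{for every interval }I .\]
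Starting from the right end of $I$, cut off consecutive intervals $I_0,I_1,\dots$ with $|I_k|_M=2^{-k-1}|I|_M$. By \eqref{eq:factor},
\[\|P_I\|_{L^2\to L^{p_n}}\le\prod_{k<n}\big(C2^{(k+1)/2}|I|_M^{-1/2}\big)^{\lambda^{-k}}\lesssim|I|_M^{-p/2},\qquad p=\frac\lambda{\lambda-1},\]
uniformly in $n$. So $\|P_I\|_{L^2\to L^\infty}\lesssim|I|_M^{-p/2}$. By time reversal and duality, the same bound holds from $L^1$ to $L^2$. To conclude, split $I$ into two parts of equal $|\cdot|_M$-measure and use \eqref{eq:factor} once more.
\end{proof}

\begin{corollary}\label{cor:HS}
We have $\E_I\|S_If\|^2\lesssim_M|I|_M^{-p}\|f\|_1^2$ for $f\in L^2$, and $\E_I\|S_I\|_\HS^2\lesssim_M|I|_M^{-p}$.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:ultra},
\[\E_I\langle S_If,g\rangle^2=\langle f\otimes f,P_I(g\otimes g)\rangle\lesssim|I|_M^{-p}\|f\|_1^2\|g\|_1^2 .\]
Take $g=\varrho_\eps(x-\cdot)$, integrate in $x$, and let $\eps\to0$ using Fatou's lemma. This gives the first bound. Doing the same with $f$ gives the second.
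\end{proof}

\subsection{Absence of coherent sets}

Corollary~\ref{cor:HS} bounds the number of singular values of $S_I$ that are close to $1$. We now show that, on mean-zero functions, with high probability there are none.

For $\Lambda\ge1$, call a doubly stochastic operator $T$ \emph{$\Lambda$-spreading} if
\[\max\{\|Tf\|,\|T^*f\|\}\le\Lambda\|f\|_1+\tfrac12\|f\|\qquad\forall f\in L^2 .\]
This property survives composition with doubly stochastic operators on either side.

\begin{lemma}\label{lem:spreading}
For every interval $I$ there is $C_I$ such that $\PP(S^\nu_I\text{ is not $\Lambda$-spreading})\le C_I/\Lambda$ for all $\nu$ and $\Lambda$.
\end{lemma}

\begin{proof}
Split $I$ into halves, so that $S_I=T_2T_1$. Take $M$ so large that both halves have positive $|\cdot|_M$-measure. Let $k(x,y)$ be the kernel of $T_1$, and let $T'$ be the operator with kernel $k'=k\one_{k>\Lambda}$. The kernel of $T_2(T_1-T')$ lies between $0$ and $\Lambda$. So $S_I$ is $\Lambda$-spreading whenever $\|T_2T'\|_\HS\le1/2$.

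The operator $T_1$ does not depend on the variables integrated in the second half, and $\|k'(\cdot,y)\|_1\le1$. Corollary~\ref{cor:HS} therefore gives
\[\E\|T_2T'\|_\HS^2=\E\int\|T_2k'(\cdot,y)\|^2\dd y\lesssim_I\E\iint k'\le\Lambda^{-1}\E\|T_1\|^2_\HS\lesssim_I\Lambda^{-1}.\]
We conclude by Markov's inequality.
\end{proof}

For a set $A\subset\T^d$, define
\[\mathfrak d_T(A)=\langle T\one_A,T\one_{A^c}\rangle=|A|-\|T\one_A\|^2 .\]
We think of $A$ as coherent when this quantity is small. Since $0\le T\one_A\le1$, we have
\begin{equation}\label{eq:defect}
\mathfrak d_T(A)\le\|T\one_A-\one_{A'}\|_1\qquad\text{for every set }A' .
\end{equation}

\begin{lemma}\label{lem:cover}
There is $N=N(\Lambda)$ with the following property. If $T$ is $\Lambda$-spreading and $\eps>0$, then $\{A:\mathfrak d_T(A)\le\eps\}$ is covered by $N$ balls of radius $N\eps$ for the distance $|A\triangle A'|$.
\end{lemma}

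\begin{proof}
The first formula for $\mathfrak d_T$ gives $\mathfrak d_T(A^c)=\mathfrak d_T(A)$ and $\mathfrak d_T(A\cap A')\le\mathfrak d_T(A)+\mathfrak d_T(A')$. Call $A$ small if $|A|\le(4\Lambda)^{-2}$, and large otherwise. For small $A$ we have $\|T\one_A\|\le\frac34|A|^{1/2}$, and hence $|A|\le3\mathfrak d_T(A)$.

Fix an integer $m>2^{16\Lambda^2}$ and take any $m$ sets of the family. Each atom of the partition they generate satisfies $\mathfrak d_T\le m\eps$. At most $16\Lambda^2$ atoms are large, and the small ones have total measure at most $3m2^m\eps$. Two of the $m$ sets contain the same large atoms, so their distance is at most $3m2^m\eps$. Thus a maximal subfamily with mutual distances greater than $3m2^m\eps$ has fewer than $m$ elements. We may take $N=3m2^m$.
\end{proof}

The next lemma says that a burst is unlikely to carry a prescribed set onto another prescribed set.

\begin{lemma}\label{lem:pattern}
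Let $M\ge1$ and $c_0,\delta>0$. For every sufficiently small dyadic $\ell$ there is $\eps>0$ with the following property. Let $|J|=\ell$ and $3J\subset[0,1]$. Freeze all variables except $\xi_J^-$, and suppose that $e_J=1$ and $t_J\in\mathcal T_M$. Then, for every $\nu$ and all Borel sets $A,A'$ with $|A|(1-|A|)\ge c_0$, the event
\[\Omega'=\big\{\|K^\nu_{[t_J-\ell,t_J]}\one_{A'}-\one_A\|_1\le\eps\big\}\]
has probability at most $\delta$.
\end{lemma}

\begin{proof}
In this proof $\PP$ and $\E$ refer to $\xi^-_J$ only, and $K=K^\nu_{[t_J-\ell,t_J]}$. Fix $n$ with $2^{-n}\le\delta/2$, and let $R$ be given by Lemma~\ref{lem:coupling}. The function $\psi=\E[\one_{\Omega'}|K\one_{A'}-\one_A|]$ has integral at most $\eps$. So the set $Z=\{\psi>\sqrt\eps\}$ has measure at most $\sqrt\eps$.

We first find points $x^i\in A\setminus Z$ and $y^i\in A^c\setminus Z$, for $1\le i\le n$, such that
\[|x^i-y^i|\le\ell^\eta,\qquad|x^i-x^j|\ge R\ell\quad(i\ne j).\]
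Suppose that fewer than $n$ pairs have been chosen. Pick $x\in\T^d$ and $h\in[0,1]^d$ uniformly and independently. Consider the chain of points $x+jh/m$, $0\le j\le m$, where $m=\lceil\sqrt d\,\ell^{-\eta}\rceil$.
\begin{itemize}
\item It starts in $A$ and ends in $A^c$ with probability $|A|(1-|A|)\ge c_0$.
\item It meets $Z$ with probability at most $(m+1)\sqrt\eps$.
\item It comes within distance $R\ell$ of a chosen $x^i$ with probability $O(n(R\ell)^{d-1})$.
\end{itemize}
Since $d\ge2$, for $\ell$ small and then $\eps$ small, some chain has the first property and neither of the others. Two consecutive points of this chain form the next pair.

For $\sigma\subset\{1,\dots,n\}$, let $z_\sigma$ be the configuration whose $i$-th point is $x^i$ if $i\in\sigma$, and $y^i$ otherwise. Let $F_\sigma$ be the set of configurations whose $i$-th point lies in $A'$ exactly when $i\in\sigma$. A union bound gives
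\[Q(z_\sigma,F_\sigma)\ge\PP(\Omega')-\sum_i\psi(z^i_\sigma)\ge\PP(\Omega')-n\sqrt\eps .\]
By Lemma~\ref{lem:coupling} we may replace $z_\sigma$ with $(x^1,\dots,x^n)$, at a cost $C\ell^c$. The $2^n$ sets $F_\sigma$ are disjoint, so
\[\PP(\Omega')\le2^{-n}+n\sqrt\eps+C\ell^c .\]
This is at most $\delta$ for $\ell$ and $\eps$ small.
\end{proof}

\begin{proposition}\label{prop:gap}
For every interval $I=[s,t]\subset[0,1]$ with $s<t$,
\[\lim_{\eps\to0}\ \sup_{\nu\in(0,1]}\PP\big(\|S^\nu_I\|_\circ>1-\eps\big)=0 .\]
\end{proposition}

\begin{proof}
Fix $\delta>0$ and split $I$ into thirds $I_1,I_2,I_3$. By Lemma~\ref{lem:spreading}, there is $\Lambda$ such that $S_{I_1}$ and $S_{I_3}$ are both $\Lambda$-spreading with probability at least $1-\delta$. Let $N=N(\Lambda)$ and $c_0=\frac14(16\Lambda)^{-2}$, and choose $M$ with $|I_2|_M>0$.

Consider the dyadic $J$ of length $\ell$ with $3J\subset I_2$. The events $\{e_J=1,\ t_J\in\mathcal T_M\}$ are independent. The sum of their probabilities is at least $\ell^{\theta-1}(|I_2|_M-4\ell)$, which tends to infinity as $\ell\to0$. Fix $\ell$ so small that one of these events occurs with probability at least $1-\delta$, and that Lemma~\ref{lem:pattern} applies with $\delta/N^2$ in place of $\delta$.

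Condition on all switches and times, select the first such $J$, and freeze everything except $\xi_J^-$. Write $S_I=T_3T_2T_1$ with $T_2=S_{t_J-\ell,t_J}$. The operators $T_1$ and $T_3$ are frozen. It suffices to show that, when they are $\Lambda$-spreading and $\eps$ is small, the conditional probability of $\{\|S_I\|_\circ>1-\eps\}$ is at most $\delta$.

On this event, take a mean-zero $f_0$ with $\|f_0\|=1$ and $\|S_If_0\|>1-\eps\ge3/4$. Set $f_i=T_if_{i-1}$. Since $T_3T_2$ is $\Lambda$-spreading, $\|f_1\|_1\ge1/(4\Lambda)$. So the positive and the negative part of $f_1$ both have integral at least $1/(8\Lambda)$. For $\lambda\in(0,\frac1{16\Lambda})$ let $A_i=\{f_i>\lambda\}$. By the Cauchy--Schwarz inequality, $A_1$ and $A_1^c$ both have measure at least $(16\Lambda)^{-2}$. Hence $|A_1|(1-|A_1|)\ge2c_0$.

Let $X_0,\dots,X_3$ be the positions, at the times $s,\,t_J-\ell,\,t_J,\,t$, of a solution of \eqref{eq:sde} with uniform initial law. Then $f_i(X_i)=\mathbf E[f_{i-1}(X_{i-1})\mid X_i]$. As in the fluctuation--dissipation relation of \cite{DE},
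\[\mathbf E|f_i(X_i)-f_{i-1}(X_{i-1})|^2=\|f_{i-1}\|^2-\|f_i\|^2\le2\eps .\]
Let $\pi_i=\mathbf E|\one_{A_i}(X_i)-\one_{A_{i-1}}(X_{i-1})|$. Then $\int\pi_i\dd\lambda\le\sqrt{2\eps}$. So for some $\lambda$ in our range, all three $\pi_i$ are at most $\eps':=48\Lambda\sqrt{2\eps}$. By conditioning on one of the two positions, we find
\[\pi_1=\|T_1^*\one_{A_1}-\one_{A_0}\|_1,\qquad\pi_2=\|T_2^*\one_{A_2}-\one_{A_1}\|_1,\qquad\pi_3=\|T_3\one_{A_2}-\one_{A_3}\|_1 .\]
By \eqref{eq:defect}, $\mathfrak d_{T_1^*}(A_1)\le\eps'$ and $\mathfrak d_{T_3}(A_2)\le\eps'$.

Lemma~\ref{lem:cover} now provides at most $N^2$ pairs $(A,A')$, which do not depend on $\xi_J^-$, such that one of them is within $N\eps'$ of $(A_1,A_2)$ in each component. For small $\eps$, this pair satisfies
\[|A|(1-|A|)\ge c_0,\qquad\|T_2^*\one_{A'}-\one_A\|_1\le(2N+1)\eps' .\]
By Lemma~\ref{lem:pattern} and a union bound, the probability that such a pair exists is at most $\delta$ when $\eps$ is small. None of the choices of constants depended on $\nu$.
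\end{proof}

\subsection{Prevalence statements and proof of Theorem~\ref{thm:threshold}}\label{sec:proof1}

Matrix elements of $S^\nu_I$ are continuous in $u$, and by \eqref{eq:lognu} it is enough to consider rational $\nu$. It also suffices to test \eqref{eq:AD} on rational intervals, and the conclusion of part ii.\ on a countable dense set of data. So both conclusions define Borel subsets of $E^{q,\alpha}$, and we only have to verify \eqref{eq:prev}.

Part ii.\ follows from Proposition~\ref{prop:above} and \eqref{eq:energy}, since the law of $V$ is tight.

For part i.\ we first choose exponents satisfying \eqref{eq:param} and \eqref{eq:gamma}.
\begin{itemize}
\item If $\alpha<1/2$, take $\theta=0$ and $a=\alpha$, with $\beta$ and $\eta-1$ close to $\alpha$.
\item Otherwise $\alpha<1/q$. Take $\theta\in(\alpha q,1)$, and then $a$, $\beta$ and $\eta-1$ small.
\end{itemize}
For a rational interval $I$ and any $\eps>0$, Fatou's lemma gives
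\[\PP\Big(\lim_{\nu\to0}\|S_I^\nu\|_\circ=1\Big)\le\sup_\nu\PP\big(\|S^\nu_I\|_\circ>1-\eps\big).\]
By Proposition~\ref{prop:gap}, the left-hand side is zero. Thus $b+W$ satisfies \eqref{eq:AD} almost surely, for every $b\in E^{q,\alpha}$. \qed

\section{Selection}\label{sec:sel}

In this section $q=\infty$, $\theta=0$ and $a=\alpha$. Then $L$ is bounded, so Corollary~\ref{cor:energy} applies to all short intervals. By \eqref{eq:param},
\[\zeta:=\tfrac1\eta-(1-\alpha)\in(0,\alpha).\]

\subsection{Commutator estimates}

For $r\in(0,1]$, let $\Gamma=\Gamma_r$ be the probability density on $\R^{2d}$ proportional to $(r^2+|h|^2)^{-d-2}$. It satisfies $|\nabla\Gamma|\lesssim\Gamma/(r+|h|)$ and $|\nabla^2\Gamma|\lesssim\Gamma/r^2$. Define a seminorm on $L^2(\T^{2d})$ by
\[[g]_r^2=\frac12\int\|\delta_hg\|^2\,\Gamma(h)\dd h=\langle g-\Gamma*g,g\rangle .\]
Since $\int|h|^2\Gamma\lesssim r^2$, the triangle inequality gives $[g]_r\lesssim\sup_{|h|\le r}\|\delta_hg\|$. The next lemma is deterministic.

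\begin{lemma}\label{lem:commutator}
Let $U_I=K_I^{\kappa_1}\otimes K_I^{\kappa_2}$ and $U_I'=K_I^{\kappa_1'}\otimes K_I^{\kappa_2'}$, with $|I|\le r^{1-\alpha}$. Then
\begin{equation}\label{eq:propagate}
[U_Ig]_r+[U_I^*g]_r\lesssim[g]_r .
\end{equation}
If all four regularizations have size at most $r^{2/\alpha}$, then also
\begin{equation}\label{eq:onestep}
|\langle(U_I-U_I')g,g'\rangle|\lesssim[g]_r[g']_r+r|I|\,\|g\|\,\|g'\| .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $g$ and $g'$ are Lipschitz. Let $I=[s,T]$, $g_t=U_{[t,T]}g$ and $g'_t=(U'_{[s,t]})^*g'$. Then
\[\partial_tg_t+v\cdot\nabla g_t+\mathcal Dg_t=0,\qquad\partial_tg_t'+v'\cdot\nabla g_t'=\mathcal D'g_t' .\]
Here $v(z)=(u*\varrho_{\eps_1}(x^1),u*\varrho_{\eps_2}(x^2))$ and $\mathcal D=\nu_1\Delta_{x^1}+\nu_2\Delta_{x^2}$, and $v',\mathcal D'$ are defined likewise. Integration by parts gives
\begin{equation}\label{eq:flux}
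\frac{\mathrm d}{\mathrm dt}\langle\Gamma*g_t,g_t'\rangle=\iint g_t(z+h)\,g_t'(z)\,k(z,h)\dd h\dd z+\langle(v'-v)\cdot\nabla\Gamma*g_t,g_t'\rangle,
\end{equation}
where $k(z,h)=\delta_hv(z)\cdot\nabla\Gamma(h)+(\mathcal D'-\mathcal D)\Gamma(h)$.

The kernel $k$ is invariant under $(z,h)\mapsto(z+h,-h)$. Moreover $\int k\dd h=0$, because $v$ is divergence free. So the double integral equals $-\frac12\iint\delta_hg_t\,\delta_hg_t'\,k$. If $\mathcal D=\mathcal D'$, or if all diffusivities are at most $r^2$, then $|k|\lesssim r^{\alpha-1}\Gamma$. In these cases the double integral is $O(r^{\alpha-1}[g_t]_r[g_t']_r)$.

The same computation applies to $[g_t]_r^2=\|g_t\|^2-\langle\Gamma*g_t,g_t\rangle$. Transport contributes $O(r^{\alpha-1}[g_t]^2_r)$ to its derivative. Diffusion contributes $-2\langle\mathcal D(g_t-\Gamma*g_t),g_t\rangle$, which is nonnegative. Gr\"onwall's lemma, run backward from $T$, gives $[g_t]_r\lesssim[g]_r$. The adjoint is treated in the same way. This proves \eqref{eq:propagate}.

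Under the second hypothesis, $\|v-v'\|_\infty\lesssim r^2$. So the last term in \eqref{eq:flux} is $O(r\|g\|\|g'\|)$. Also $|\langle g_t-\Gamma*g_t,g_t'\rangle|\le[g_t]_r[g_t']_r$. Integrating \eqref{eq:flux} over $I$ and using \eqref{eq:propagate}, we obtain the required bound for
\[\langle g_s,g_s'\rangle-\langle g_T,g_T'\rangle=\langle(U_I-U_I')g,g'\rangle .\qedhere\]
\end{proof}

By averaging, \eqref{eq:propagate} also holds for products of operators $P$ over consecutive intervals of total length at most $r^{1-\alpha}$. Likewise \eqref{eq:onestep} holds for $P_I-P_I'$, where $P'_I=\E_IU'_I$.

\subsection{Comparison of regularizations}

\begin{lemma}\label{lem:gain}
Let $r$ be small and $\frac12r^{1-\alpha}\le|I|\le r^{1-\alpha}$. Suppose that $\kappa_1=\kappa_2=(\nu,0)$, or that $|\kappa_1|,|\kappa_2|\le r$. Then
\[[P_Ig]_r^2\lesssim r^\zeta\big(\|g\|^2-\|P_Ig\|^2+|I|\,\|g\|_\infty^2\big).\]
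\end{lemma}

\begin{proof}
Split $I$ into $m\sim r^{-\zeta}$ consecutive intervals $I_i$, of a common length $\tau\in[r^{1/\eta},2r^{1/\eta}]$. Let $F_i=P_{I_i}\cdots P_{I_m}g$ and $F_{m+1}=g$. The complement of $\mathcal O_{R\tau}$ has measure $O(\tau)$. So \eqref{eq:propagate} and Corollary~\ref{cor:energy} give, for each $i\le m$,
\[[F_1]_r^2\lesssim[F_i]_r^2\lesssim\|F_{i+1}\|^2-\|F_i\|^2+\tau\|g\|^2_\infty .\]
Averaging over $i$ proves the claim with $F_1$ in place of $P_Ig$. Since $P_Ig=\E_IF_1$, we conclude by Jensen's inequality, applied to both $[\cdot]_r^2$ and $\|\cdot\|^2$.
\end{proof}

\begin{proposition}\label{prop:cauchy}
For all intervals $I\subset[0,1]$, all regularizations $\kappa,\kappa'$ and all $f,f'\in C^1(\T^d)$,
\[\E\big\langle(S_I^\kappa-S_I^{\kappa'})f,f'\big\rangle^2\lesssim(|\kappa|+|\kappa'|)^c\,\|f\|_{C^1}^2\|f'\|_{C^1}^2 .\]
\end{proposition}

\begin{proof}
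Define $r$ by $r^{2/\alpha}=\max\{|\kappa|,|\kappa'|\}$. We may assume that $r$ is small. Expanding the square, the left-hand side equals
\[\E\big\langle(P_I^{\kappa,\kappa}-P_I^{\kappa,\kappa'}-P_I^{\kappa',\kappa}+P_I^{\kappa',\kappa'})(f'\otimes f'),\,f\otimes f\big\rangle,\]
where the superscripts indicate the two regularizations. It therefore suffices to show, for any two of these operators, that
\begin{equation}\label{eq:PP}
|\langle(P_I-P_I')g,g'\rangle|\lesssim r^\zeta\qquad\text{whenever }\|g\|_{C^1},\|g'\|_{C^1}\le1 .
\end{equation}
Note that $[g]_r,[g']_r\lesssim r$. If $|I|\le r^{1-\alpha}$, then \eqref{eq:PP} follows from \eqref{eq:onestep}.

Otherwise, split $I$ into intervals $I_1,\dots,I_n$ as in Lemma~\ref{lem:gain}. Put
\[g_k=P_{I_{k+1}}\cdots P_{I_n}g,\qquad g_k'=(P'_{I_1}\cdots P'_{I_{k-1}})^*g' .\]
By \eqref{eq:factor} and \eqref{eq:onestep},
\[|\langle(P_I-P_I')g,g'\rangle|=\Big|\E_I\sum_{k=1}^n\langle(P_{I_k}-P'_{I_k})g_k,g_k'\rangle\Big|\lesssim r+\E_I\sum_{k=1}^n[g_k]_r[g_k']_r .\]
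By Lemma~\ref{lem:gain},
\[\sum_{k=1}^n[g_k]_r^2\lesssim r^2+r^\zeta\sum_{k<n}\big(\|g_{k+1}\|^2-\|g_k\|^2+|I_{k+1}|\big)\lesssim r^\zeta .\]
By time reversal the same bound holds for the $g_k'$. The Cauchy--Schwarz inequality gives \eqref{eq:PP}.
\end{proof}

\subsection{Anomalous regularization}

Let $\Pi_N$ be the projection onto the frequencies $|k|>N$ on $\T^d$. For a random function $F$ of $(s,t)$, set
\[\mathcal N(F)^2=\E\iint_{0<s<t<1}F(s,t)^2\dd s\dd t .\]

\begin{proposition}\label{prop:reg}
If \eqref{eq:gamma} holds, then $\mathcal N(\|\Pi_NS^\nu\|)+\mathcal N(\|S^\nu\Pi_N\|)\lesssim N^{-c}$ for all $N\ge1$.
\end{proposition}

\begin{proof}
We first show that high frequencies are dissipated quickly on average. Let $G_I=\E_I[S_I^*S_I]$, so that $0\le G_I\le1$ as an operator. By Corollary~\ref{cor:HS}, $|\langle G_If,f'\rangle|\lesssim|I|^{-p}\|f\|_1\|f'\|_1$. So $G_I$ has a kernel bounded by $C|I|^{-p}$, with which we identify it.

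Let $N$ be large, $r=1/N$ and $\delta=N^{-\zeta/(2p+2)}$. Since $\zeta<\alpha<1/2$, we have $r^{1-\alpha}\le\delta/2$. Split an interval $I$ of length $\delta$ into an initial part $I'$ of length $r^{1-\alpha}$ and the remainder $I''$. Then $G_I=\E_I[P_{I'}G_{I''}]$ as kernels. By Plancherel's theorem and Lemma~\ref{lem:gain},
\[\|\Pi_NG_I\|\le\|\Pi_NG_I\|_\HS\lesssim[G_I]_r\lesssim r^{\zeta/2}\delta^{-p}=\delta .\]
It follows that $G_I\le1-\Pi_N+C\delta$ as operators.

Fix $s$ and let $\mathcal E(t)=\E\|S_{s,t}\|_\HS^2$, so that $\mathcal E(t)\lesssim(t-s)^{-p}$. The operator $S_{s,t}$ does not depend on the variables integrated by $\E_{[t,t+\delta]}$. Hence
\[\mathcal E(t+\delta)=\E\operatorname{tr}\big(S_{s,t}^*G_{[t,t+\delta]}S_{s,t}\big)\le(1+C\delta)\mathcal E(t)-\E\|\Pi_NS_{s,t}\|^2_\HS .\]
We integrate over $s+\lambda\le t\le1-\delta$, and use $\|\Pi_NS_{s,t}\|\le1$ for the remaining $t$. This gives
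\[\E\int_s^1\|\Pi_NS_{s,t}\|^2\dd t\lesssim\lambda+\delta+\delta\lambda^{-p}.\]
The choice $\lambda=\delta^{1/(p+1)}$ proves the first bound. The second follows by time reversal.
\end{proof}

\subsection{Prevalence statements and proof of Theorems~\ref{thm:selection},~\ref{thm:turbulent}}

\begin{proof}[Proof of Theorem~\ref{thm:selection}]
For smooth $f$ and $f'$, the equation shows that $\langle S^\kappa_{s,t}f,f'\rangle$ is Lipschitz in $(s,t)$, uniformly in $\kappa$. So it is enough to consider rational $s,t$, and $f,f'$ in the real Fourier basis. Together with \eqref{eq:lognu}, this also shows that the conclusion defines a Borel set.

Let $u=b+W$. By Proposition~\ref{prop:cauchy}, the variables $Z^\kappa=\langle S^\kappa_{s,t}f,f'\rangle$ converge in $L^2(\PP)$ to some $Z^0$ as $|\kappa|\to0$, and $\E|Z^\kappa-Z^0|^2\lesssim|\kappa|^c$. The convergence is therefore almost sure along $\kappa=(0,2^{-n})$ and along $\kappa=(n^{-2/c},0)$. In the second sequence, the ratio of consecutive diffusivities tends to $1$. By \eqref{eq:lognu}, the convergence extends to the whole family $\nu\to0$. This proves \eqref{eq:prev}.
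\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:turbulent}]
Since $\alpha<1/2$, we may assume \eqref{eq:gamma}. Within the set of Theorem~\ref{thm:selection}, the three bounds define a Borel set. Indeed, a) and c) can be tested on rational times, and the integral in b) is lower semicontinuous in $u$. It remains to prove them almost surely for $u=b+W$. By Fatou's lemma, the estimates of Propositions~\ref{prop:cauchy} and~\ref{prop:reg} extend to the weak limit $S^0$, and $\E\|S^0_{s,t}\|^2_\HS<\infty$.

\emph{Convergence in norm.} We decompose $S^\nu-S^0$ into the block $(1-\Pi_N)(S^\nu-S^0)(1-\Pi_N)$ and the rest. The block has $O(N^{2d})$ entries in the Fourier basis, which we estimate by Proposition~\ref{prop:cauchy}. The rest is controlled by Proposition~\ref{prop:reg}. This gives
\[\mathcal N(\|S^\nu-S^0\|)\lesssim N^{-c}+N^{d+2}\nu^c .\]
Optimizing in $N$, we get $\mathcal N(\|S^\nu-S^0\|)\lesssim\nu^{c_1}$ for some $c_1>0$. Set $\nu_n=n^{-2/c_1}$. By \eqref{eq:lognu}, $\|S^\nu-S^{\nu_n}\|\lesssim1/n$ for $\nu\in[\nu_{n+1},\nu_n]$. Hence
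\begin{equation}\label{eq:normconv}
\mathcal N\Big(\sup_{\nu\le\nu_m}\|S^\nu-S^0\|\Big)\lesssim\frac1m+\sum_{n\ge m}\frac1{n^2}\lesssim\frac1m .
\end{equation}
Call $[s',t']$ \emph{good} if $S^\nu_{s',t'}\to S^0_{s',t'}$ in norm and $\|S^0_{s',t'}\|_\HS<\infty$. We have shown that, almost surely, almost every interval is good. In particular every interval $[s,t]$ contains a good interval $[s',t']$.

\emph{Part a).} By Section~\ref{sec:proof1}, the same field $u$ satisfies \eqref{eq:AD} almost surely. Thus
\[\limsup_{\nu\to0}\|S^\nu_{s,t}\|_\circ\le\lim_{\nu\to0}\|S^\nu_{s',t'}\|_\circ<1 .\]
For $\nu$ bounded away from zero we use $\|S^\nu_{s,t}\|_\circ\le e^{-4\pi^2\nu(t-s)}$.

\emph{Part b).} Let $\Theta_N(s,t)=\sup_\nu\|\Pi_NS^\nu_{s,t}\|$. For $\nu\le\nu_m$ we use \eqref{eq:normconv}. For $\nu\ge\nu_m$ we use \eqref{eq:lognu} and a net of mesh $1/m$ in $\log\nu$, which has $O(m^2)$ points. With Proposition~\ref{prop:reg} this gives $\mathcal N(\Theta_N)\lesssim m^{-1}+m^2N^{-c}$. Optimizing in $m$, we get $\mathcal N(\Theta_N)\lesssim N^{-c_2}$ for some $c_2>0$.

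Since $\Theta_N(0,t)\le\Theta_N(s,t)\le1$, averaging over $s\in(0,N^{-c_2})$ gives
\[\E\int_0^1\Theta_N(0,t)^2\dd t\lesssim N^{-c_2}.\]
Every contraction $T$ satisfies $\|T\|^2_{L^2\to H^\sigma}\lesssim1+\sum_{j\ge0}4^{j\sigma}\|\Pi_{2^j}T\|^2$. So the integral in b) has finite expectation if $2\sigma<c_2$. For almost every $t$, the family $f_t^\nu$ is then bounded in $H^\sigma$ and weakly convergent, hence strongly convergent in $L^2$. We conclude by dominated convergence.

\emph{Part c).} We have $S^\nu_{s,t}=S^\nu_{t',t}S^0_{s',t'}S^\nu_{s,s'}+o(1)$ in norm. The Hilbert--Schmidt norm is weakly lower semicontinuous, so $\|S^0_{s,t}\|_\HS\le\|S^0_{s',t'}\|_\HS$. Finitely many good intervals serve all $[s,t]$ with $t-s\ge\delta$. This proves the bound.

Finally, let $\Sigma$ be the closed set of pairs $(x,y)$ joined by an integral curve of $u$ over $[s,t]$. The laws of the solutions of \eqref{eq:sde} with $X_s$ uniform are tight, and their limits as $\nu\to0$ are carried by integral curves. So the limiting law of $(X_s,X_t)$ is carried by $\Sigma$. This law has uniform marginals and a density, given by the kernel of $S^0_{s,t}$. Therefore almost every section of $\Sigma$ has positive measure.
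\end{proof}

\section{Further comments and future directions}\label{sec:further}

Below $\alpha_c$, anomalous dissipation needs no special design: it is a property of almost every incompressible field. For fields with bounded H\"older norm, it is the failure of selection that is exceptional. Several questions remain open.

\begin{enumerate}[1.]
\item Theorem~\ref{thm:threshold} does not cover the critical exponent $\alpha=\alpha_c$. Theorem~\ref{thm:selection} does include $\alpha=1/2$.
\item For $q<\infty$ we obtain dissipation only along sequences of diffusivities, and no selection. When $\alpha<1/q$, the field $b$ can mix down to scale $\ell$ in a time much shorter than $\ell$, before sweeping has any effect. This suggests that $1/q$ is the threshold for generic selection. We have not proved either direction.
\item Our exponent $\sigma$ is small. The heuristic argument of the introduction suggests the value $\frac12-\alpha$ for generic fields in $E^{\infty,\alpha}$. This is below the Obukhov--Corrsin exponent $\frac{1-\alpha}2$.
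\item The identity \eqref{eq:factor} relies on independence in time. The method therefore says nothing about prevalence among autonomous fields, or about fields constrained to solve a fluid equation.
\end{enumerate}

\end{document}
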